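# Co-nondeterminism in circuit minimization: Minimum Equivalent Circuit is Σ₂ᵖ-complete

Claude

*Autonomous unpublished manuscript*

**Abstract**

Minimizing a Boolean expression is the problem that led Meyer and Stockmeyer (1972) to the polynomial hierarchy. It has been classified for DNFs by Umans (JCSS 2001) and for general formulas by Buchfuhrer and Umans (JCSS 2011). For circuits the question has remained open. The proofs for formulas charge a price for every use of an expensive subexpression, whereas a circuit pays for it only once.

We show that deciding whether a given circuit has an equivalent circuit of size at most $k$ is $\Sigma_2^p$-complete under deterministic polynomial-time many-one reductions. Even approximating the minimum size within a factor of $1.04$ is $\Sigma_2^p$-hard. Both statements hold for the De Morgan basis and for the full binary basis. Part of the reduction resembles the co-nondeterministic compositions of Kratsch (SODA 2012). We compose exponentially many instances of the tautology problem and run the composition inside the circuit to be minimized, with its guesses as input variables. The outcome controls a family of long AND-OR chains, each of which costs one gate per variable unless its value is needed at two different times. As a consequence, recognizing minimum circuits is not in $\Sigma_2^p$ unless the polynomial hierarchy collapses.

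## 1 Introduction

The basic task of logic synthesis is to replace a Boolean circuit by a smallest one computing the same function. Its decision version has two natural quantifiers: *there is* a small circuit which agrees with the given one on *all* inputs. Meyer and Stockmeyer [10] used the corresponding problem for formulas to motivate the polynomial hierarchy. Circuit minimization is a textbook example of a problem on the second level of that hierarchy [12].

Proving completeness for this level has been difficult. Umans [16] did so for formulas in disjunctive normal form. For general formulas, Hemaspaandra and Wechsung [3] proved hardness for parallel access to NP. Buchfuhrer and Umans [1] then obtained $\Sigma_2^p$-completeness under Turing reductions, and left the case of circuits open. Recently, Jaakkola [8] proved completeness for formulas under many-one reductions.

A central tool in [1] is *weighting*. A variable is replaced by a gate on many fresh variables, so that each of its occurrences becomes expensive. A circuit evaluates such a gate once and distributes the result for free. A hardness proof for circuits therefore needs some other reason why a piece of work must be done twice.

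**The minimization problem.** We study the following problem.

> MINIMUM EQUIVALENT CIRCUIT
> **Input:** A single-output Boolean circuit $\Gamma$ and an integer $k$.
> **Question:** Does some circuit of size at most $k$ compute the same function as $\Gamma$?

It lies in $\Sigma_2^p$ and is easily seen to be coNP-hard. To our knowledge, no $\Sigma_2^p$-hardness was known, even under Turing or randomized reductions. The problem differs from the Minimum Circuit Size Problem, whose input is a whole truth table and which lies in NP. The hardness results for multi-output and partial truth tables [6, 4] accordingly concern the first level of the hierarchy.

**Our work.** We prove that MINIMUM EQUIVALENT CIRCUIT is $\Sigma_2^p$-complete under deterministic many-one reductions, and $\Sigma_2^p$-hard to approximate within a factor of $1.04$ (Theorem 1). Unless the hierarchy collapses, an NP oracle thus does not suffice to approximate circuit size within this factor (Corollary 1). Under the same assumption, minimality of a circuit has no short certificates that can be checked with an NP oracle (Corollary 2). The only external result used in the proofs is the $\Sigma_2^p$-completeness of satisfiability with two quantifiers.

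**Techniques and related work.** Part of our reduction resembles Kratsch's kernelization lower bound for a Ramsey-type problem [9]. That proof embeds many instances into a host whose optimum is otherwise known. What cannot be computed is guessed, and only one side of each guess is checked: a bad guess can do no more than produce a **yes**-instance.

We treat a formula $\exists\alpha\,\forall\beta\,\psi(\alpha,\beta)$ as the OR of exponentially many tautology instances and compose them with similar one-sided checks. Each computation path outputs a set, and a failed guess outputs a set that is trivial to hit. If the formula is true, a few elements hit the outputs of all paths. If it is false, more than half of all elements are needed. The guesses then become *input variables* of a circuit. An equivalent circuit must be correct on every computation path, so the resulting reduction is deterministic. The hitting set problem that arises on the way is Umans's succinct set cover, which is also the source problem in [1]. Its inapproximability was proved using dispersers [15, 14], and our composition is a self-contained version of that argument with the parameters we need.

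The new ingredient is the embedding of this problem into a circuit, which is best explained by an example. Consider the chain
$$f(s)=(\cdots(((s\wedge x_1)\vee x_2)\wedge x_3)\cdots)\vee x_L .$$
Depending on the $x_j$, it is constantly zero, constantly one, or passes $s$ through. One evaluation costs one gate per variable, but $s$ must be chosen beforehand.

Now take two chains on disjoint variables, and ask whether both are constantly zero or both are constantly one. Whichever chain is evaluated first, one bit does not tell its three states apart. If we may evaluate *either* chain twice, the problem disappears: the first evaluation tells us which of the two alternatives to test. With many chains and many such questions, the chains that are evaluated twice must form a hitting set.

To turn this into a lower bound for arbitrary circuits, we cut a circuit with few surplus gates into few read-once pieces. We then count subfunctions in the manner of Nechiporuk [11]. Circuits close to the trivial size bound also play a role in work on truth-table minimization [5, 2].

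**Organization.** Section 2 fixes notation. Section 3 proves the decomposition into read-once pieces. Section 4 embeds hitting set instances into circuits and bounds the circuit size from both sides. Section 5 presents the composition and the main theorem, and Section 6 lists open questions.

## 2 Preliminaries

**Circuits.** We fix a basis of gates of fan-in at most two that contains $\wedge$, $\vee$ and $\neg$. The *size* of a circuit is its number of gates, where unary gates may either be counted or be free. This covers the De Morgan basis under both conventions, the basis $U_2$, and the full binary basis $B_2$. We write $\mathrm{size}(F)$ for the minimum size of a circuit computing $F$.

Our upper bounds use only $\wedge,\vee,\neg$ and count every gate. Our lower bounds are for *binary circuits*, in which there are no constants and each gate has exactly two incoming wires and computes an arbitrary function of them. Let $C(F)$ be the minimum number of gates of a binary circuit for $F$. If $F$ depends on at least two variables, then constants and unary gates can be absorbed into binary gates, so $C(F)\le \mathrm{size}(F)$. A *node* is a variable or a gate.

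**The second level.** We reduce from the following problem, which is $\Sigma_2^p$-complete under polynomial-time many-one reductions [10, 13, 17].

> $\Sigma_2$-SAT
> **Input:** A Boolean formula $\psi(\alpha,\beta)$, where $\alpha$ consists of $m\ge1$ variables.
> **Question:** Is there an $\alpha\in\{0,1\}^m$ such that $\psi(\alpha,\beta)=1$ for all $\beta$?

**Set circuits.** Let $D$ be a circuit over $\wedge,\vee,\neg$ with input $y$, with $n$ outputs, and with $|D|$ gates. We read its output as the characteristic vector of a set $e(y)\subseteq[n]$. We call $D$ a *set circuit* if $|e(y)|\ge2$ for all $y$. A *hitting set* is a set $I\subseteq[n]$ that meets every $e(y)$, and $\tau(D)$ is the minimum size of a hitting set.

## 3 Lower bounds for circuit size

A function that depends on $N$ variables needs at least $N-1$ binary gates. In this section we show that a circuit close to this bound consists of few pieces, each of which receives one bit from the rest of the circuit and returns one bit.

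**Definition 1.** *Let $X$ be a set of variables of a binary circuit. A* cell decomposition *partitions $X$ into single* loose *variables and nonempty sets called* cells. *Each cell $Z$ has a gate $\rho(Z)$, its* root, *and at most one node $h(Z)$, its* entry, *such that the following hold.*

- **(C1)** *Every path from a variable of $Z$ to the output, or to the entry of any cell, contains $\rho(Z)$.*
- **(C2)** *The value of $\rho(Z)$ is a function of the variables in $Z$ and the value of $h(Z)$, if the entry exists. In that case there is a path of positive length from $h(Z)$ to $\rho(Z)$.*

**Lemma 1.** *Let $F$ depend on each variable of a set $X$ with $|X|\ge2$, and possibly on further variables. If $C(F)=|X|+E$, then every minimum binary circuit for $F$ has a cell decomposition of $X$ with at most $5E+6$ parts.*

*Proof.* Let $S=|X|+E$. By minimality every gate has a path to the output. Discard unused variables, and let $r$ be the number of remaining variables outside $X$. There are $2S$ wires, and every node other than the output has out-degree at least one. Hence
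$$\sum_{v\ne\text{output}}(\mathrm{outdeg}(v)-1)=2S-(S-1+|X|+r)=E+1-r. \tag{1}$$

Call a node *shared* if it has out-degree at least two or is a variable outside $X$. Let $\sigma$ be the number of shared nodes that are gates or belong to $X$. By (1) we have $\sigma\le E+1-r$. The number $W$ of wires leaving shared nodes therefore satisfies
$$W=(E+1-r)+\sigma+r\le 2E+2 .$$

Define *active* wires in topological order: a wire is active if it leaves a shared node, or if it leaves a gate with an active incoming wire. A *junction* is a gate with two active incoming wires. Suppose that there are $J$ junctions, and that $G$ gates have at least one active incoming wire. Then there are exactly $G+J$ active wires. Each of them leaves a shared node or is the only outgoing wire of one of these $G$ gates. Thus $G+J\le W+G$, that is, $J\le W$.

The shared variables in $X$ are the loose variables. From any other $x\in X$, walk along the unique outgoing wires. Stop at the first node that is shared, is the output, or has its outgoing wire entering a junction. The wire leaving $x$ is not active, so the walk stops at a gate. The walk never visits a junction. Variables whose walks stop at the same gate form a cell, with that gate as its root. Since a root is a shared gate, the output, or a predecessor of a junction, the number of parts is at most
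$$\sigma+1+2J\le (E+1)+1+(4E+4)=5E+6 .$$

It remains to define the entries. Start at $\rho(Z)$ and follow active wires backwards. At a gate that is not a junction there is at most one such wire. If we reach a shared node or a junction after at least one step, we stop and let it be $h(Z)$. Otherwise $Z$ has no entry.

Apart from the wires followed, all wires entering the gates visited before $h(Z)$ are inactive. An inactive wire is the output of a tree of non-shared gates, possibly a single leaf, whose leaves are non-shared variables of $X$. The walks from these leaves run through the tree and then along the backward path to $\rho(Z)$. So the leaves belong to $Z$, which proves (C2).

Finally, a path starting in $Z$ must follow the walk to $\rho(Z)$. No earlier node of that walk is shared, a junction, or the output. This proves (C1). □

By (C1), the output is determined by the value of $\rho(Z)$ and the variables outside $Z$. The next lemma combines this with the fact that a cell has only one entry.

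**Lemma 2.** *Let $Z$ be a cell, let $Z'\subseteq Z$, and fix the variables of $Z\setminus Z'$. As the assignment to the variables outside $Z$ varies, $F$ restricts to at most two non-constant functions of $Z'$, up to negation.*

*Proof.* There is no path from $Z$ to $h(Z)$, since (C1) and (C2) would then give a cycle. So an assignment outside $Z$ fixes the value of $h(Z)$. By (C2), the root then computes one of at most two functions of $Z'$. By (C1), the output is constant, equal to the root, or equal to its negation. □

## 4 The embedding construction

Let $D$ be a set circuit with $n$ outputs, and let $L\ge2$ be even. We construct a Boolean function $F=\mathit{Embed}(D,L)$ whose circuit size is $nL$ plus a term governed by $\tau(D)L$.

For each $i\in[n]$ there is a *block* of variables $x_{i,1},\dots,x_{i,L}$. Let $X$ be the set of all $nL$ block variables. Block $i$ defines the chain $f_i(s)=c_L$, where
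$$c_0=s,\qquad c_j=\begin{cases}c_{j-1}\wedge x_{i,j}& j\text{ odd},\\ c_{j-1}\vee x_{i,j}& j\text{ even}.\end{cases}$$
We call $x_{i,j}$ *odd* or *even* according to $j$. The *neutral* value of an odd variable is $1$, and that of an even variable is $0$. A neutral variable passes $c_{j-1}$ on, and a non-neutral one overwrites it. Since $f_i$ is monotone in $s$, the block is in one of three *states*: *zero* if $f_i\equiv0$, *one* if $f_i\equiv1$, and *open* if $f_i(s)=s$.

The remaining variables are the input $y$ of $D$, a bit $z$, and bits $w_i,s_i$ for $i\in[n]$. Define
$$F=\begin{cases}\displaystyle\bigwedge_{i\in e(y)} f_i(0)\ \vee\ \bigwedge_{i\in e(y)}\neg f_i(1) & \text{if } z=0,\\[3ex] \displaystyle\bigvee_{i\in[n]}\bigl(w_i\wedge f_i(s_i)\bigr)&\text{if } z=1.\end{cases}$$
For $z=0$, the function asks whether the blocks in $e(y)$ are all in state one or all in state zero. The case $z=1$ will keep different blocks in different cells.

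**Lemma 3.** *Given $D$, $L$ and a hitting set $I$, one can construct a circuit over $\wedge,\vee,\neg$ for $F$ with at most $(n+|I|)L+|D|+20n$ gates, in time polynomial in this bound and the input length.*

*Proof.* Evaluate $D$, and evaluate $f_i(0)$ for each $i\in I$. Compute
$$t=\bigvee_{i\in I}\bigl([i\in e(y)]\wedge f_i(0)\bigr).$$
For each $i\in[n]$, let $s_i'=s_i$ if $z=1$, let $s'_i=\neg t$ if $z=0$, and evaluate $v_i=f_i(s'_i)$. If $z=1$, output $\bigvee_i(w_i\wedge v_i)$. If $z=0$, output whether $v_i=t$ for all $i\in e(y)$.

Correctness is clear for $z=1$, so let $z=0$. If $t=1$, then some block of $e(y)$ is in state one. Hence $F=\bigwedge_{i\in e(y)}f_i(0)$, which is what the circuit tests. If $t=0$, then $f_i(0)=0$ for all $i\in I\cap e(y)$, and this set is nonempty. Hence $F=\bigwedge_{i\in e(y)}\neg f_i(1)$, which again is what the circuit tests.

The chains use $(n+|I|)L$ gates. Outside $D$ and the chains, $2n$ gates suffice for $t$, another $2n$ for the $s_i'$, $2n$ for the case $z=1$, and $7n$ for the case $z=0$. At most $8$ further gates provide the constant $0$, common subexpressions and the final selection. As $n\ge2$, these add up to at most $20n$. □

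For the lower bound we use the following observation. Set $z=1$, make all variables of block $i$ other than $x_{i,j}$ neutral, and let $s_i$ be the neutral value of $x_{i,j}$. Then
$$f_i(s_i)=x_{i,j}. \tag{2}$$
In particular, $F$ depends on every variable of $X$, so Lemma 1 applies.

**Lemma 4.** *In a cell decomposition of $X$ in a binary circuit for $F$, every cell is contained in one block. A cell whose variables are all odd or all even has at most two variables.*

*Proof.* Throughout the proof, $z=1$ and all block variables not mentioned are neutral.

Suppose that a cell contains variables $x$ and $x'$ from different blocks $i$ and $i'$. Choose $s_i$ and $s_{i'}$ as in (2). By varying only $w$, we can restrict $F$ to each of $x$, $x'$ and $x\vee x'$. This contradicts Lemma 2.

Now suppose that a cell $Z$ in block $i$ consists of odd variables, among them $x_{i,j_1},x_{i,j_2},x_{i,j_3}$ with $j_1<j_2<j_3$. Let $w$ select only block $i$, and set $s_i=1$. Then $F$ restricts to $x_{i,j_1}\wedge x_{i,j_2}\wedge x_{i,j_3}$. The variables $x_{i,j_1+1}$ and $x_{i,j_2+1}$ are even, so they lie outside $Z$. Setting the first to $1$ gives $x_{i,j_2}\wedge x_{i,j_3}$, and setting the second to $1$ gives $x_{i,j_3}$. These three functions contradict Lemma 2. For even variables, exchange $\wedge$ with $\vee$ and $0$ with $1$. □

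**Lemma 5.** $C(F)\ge nL+\tau(D)L/10-2$.

*Proof.* Write $C(F)=nL+E$. Take a minimum binary circuit for $F$ and the decomposition from Lemma 1. Call a block *light* if some cell contains both an odd and an even variable of it, and *heavy* otherwise. By Lemma 4, a heavy block is a union of at least $L/2$ parts. So there are at most $(10E+12)/L$ heavy blocks. We show that they form a hitting set, which gives $E\ge\tau(D)L/10-2$.

Suppose instead that all blocks in some $e=e(y)$ are light. For each $i\in e$, choose a cell $Z_i$ containing an odd variable $a_i$ and an even variable $b_i$ of block $i$. Fix this $y$, set $z=0$, fix $w$ and the $s_i$ arbitrarily, and make all other block variables neutral. Whichever of $a_i,b_i$ comes first in the chain, the settings
$$(a_i,b_i)=(0,0),\quad(1,0),\quad(1,1)$$
put block $i$ into the states zero, open and one, respectively.

Fix a topological order of the circuit, and choose $i\in e$ such that $\rho(Z_i)$ comes first among the chosen roots. For no $i'\in e$ is there a path from $Z_{i'}$ to $h(Z_i)$. Indeed, by (C1) such a path would contain $\rho(Z_{i'})$, and by (C2) this root would then strictly precede $\rho(Z_i)$. So the entry of $Z_i$, if it exists, has a constant value under our restriction.

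By Lemma 4, the cell $Z_i$ contains no variable of another block. Hence the value of $\rho(Z_i)$ depends only on $(a_i,b_i)$, and two of the three settings give it the same value. By (C1), these two settings give the same value of $F$, whatever the states of the other blocks in $e$ are.

However, $e\setminus\{i\}$ is nonempty. If all its blocks are in state zero, then $F=1$ exactly when block $i$ is in state zero. If they are all in state one, then $F=1$ exactly when block $i$ is in state one. So $F$ distinguishes any two of the three settings, a contradiction. □

## 5 A hardness result for Minimum Equivalent Circuit

It remains to compose the $2^m$ tautology instances $\psi(\alpha,\cdot)$ into one set circuit. We first provide the host. It assigns a small set to every prefix of an assignment $\alpha$, in such a way that half of the universe can contain only few of these sets. The proof is the collision argument behind the leftover hash lemma [7].

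**Lemma 6.** *Given $m\ge1$, one can construct in time polynomial in $m$ a set $U$ of size $n\ge4$ and an integer $Q=O(m)$ with the following property. Every binary string $p$ of length at most $m$ has a nonempty set $N(p)\subseteq U$, computable in time polynomial in $m$, such that*

1. *$|N(p)|\le n/(1000(m+1))$ for every $p$, and*
2. *every $I\subseteq U$ with $|I|\le n/2$ contains $N(p)$ for at most $2Q$ strings $p$.*

*Proof.* Let $Q=2^b$ and $q$ be the smallest powers of two with $Q\ge1000(m+1)$ and $q\ge2mQ$. Fix a surjective $\mathbb F_2$-linear map $\pi:\mathbb F_q\to\mathbb F_2^b$. To $p=p_1\cdots p_j$ associate the polynomial
$$\hat p(\xi)=\xi^j+\sum_{i=1}^{j}p_i\,\xi^{i-1}$$
over $\mathbb F_q$. Different strings give different polynomials of degree at most $m$. Let $U=\mathbb F_q\times\mathbb F_q\times\mathbb F_2^b$ and
$$N(p)=\bigl\{(\xi,\eta,\pi(\eta\,\hat p(\xi))) : \xi,\eta\in\mathbb F_q\bigr\}.$$
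Then $|N(p)|=n/Q$, which gives the first property.

Say that $p$ and $p'$ *collide* at $(\xi,\eta)$ if $\pi(\eta\,\hat p(\xi))=\pi(\eta\,\hat p'(\xi))$. For $p\ne p'$, the polynomial $\hat p-\hat p'$ has at most $m$ roots. At every other $\xi$, a $1/Q$ fraction of the $\eta$ give a collision. So distinct strings collide at a uniformly random $(\xi,\eta)$ with probability at most $m/q+1/Q\le 3/(2Q)$.

Let $|I|\le n/2$, and suppose that $I$ contains $N(p)$ for exactly $\ell\ge1$ strings. Draw $p$ and $p'$ independently and uniformly from these strings. Let $d_{\xi,\eta}\ge1$ be the number of elements of $I$ whose first two coordinates are $(\xi,\eta)$. The average of the $d_{\xi,\eta}$ is at most $Q/2$.

At a fixed $(\xi,\eta)$, the strings $p$ and $p'$ yield independent samples from one distribution on at most $d_{\xi,\eta}$ values. They therefore collide with probability at least $1/d_{\xi,\eta}$. Averaging over $(\xi,\eta)$ and using convexity, we get
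$$\frac1\ell+\frac{3}{2Q}\ \ge\ \mathbb E\Bigl[\frac1{d_{\xi,\eta}}\Bigr]\ \ge\ \frac2Q .$$
Hence $\ell\le2Q$. □

For a set $P$ of strings of length at most $m$, let $\partial P$ consist of the strings $p\notin P$ of length at most $m$ such that $p$ is empty or deleting its last bit gives a string in $P$. Note that $|\partial P|\le2|P|+1$.

The algorithm *Compose* guesses a set $e$ together with a reason why a solution must meet it. The reason is that every assignment $\alpha$ is either refuted explicitly or has a prefix $p$ for which $N(p)$ meets $e$. If the reason does not check out, the algorithm returns all of $U$.

---

**Algorithm 1** *Compose*

**Input:** An instance $\psi(\alpha,\beta)$ of $\Sigma_2$-SAT.
**Output:** A subset of $U$ with at least two elements.

1. Construct $U$ and $Q$ as in Lemma 6.
2. Guess a set $e\subseteq U$ and a set $P$ of at most $2Q$ strings of length at most $m$.
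3. For every $\alpha\in P$ of length $m$, guess an assignment $\beta_\alpha$.
4. If $\psi(\alpha,\beta_\alpha)=1$ for one of these $\alpha$, **return** $U$.
5. If $|e|<2$, or if $e\cap N(p)=\emptyset$ for some $p\in\partial P$, **return** $U$.
6. **return** $e$.

---

**Lemma 7.** *Given $\psi$, one can construct in polynomial time a set circuit $D$ with $n$ outputs such that $\tau(D)\le n/1000$ if $\psi$ is a **yes**-instance, and $\tau(D)>n/2$ otherwise.*

*Proof.* Identify $U$ with $[n]$. Encode the guesses of *Compose* by a string $y$ of fixed polynomial length, and let malformed strings lead to the output $U$. Given $y$, the algorithm runs in deterministic polynomial time. So we can construct in polynomial time a circuit $D$ such that $e(y)$ is its output on the path $y$. Every output has at least two elements.

Suppose first that $\psi(\alpha^*,\cdot)$ is a tautology. Let $I$ be the union of the sets $N(p)$ over the $m+1$ prefixes $p$ of $\alpha^*$. Then $I$ is nonempty and $|I|\le n/1000$. Certainly $I$ meets $U$. On a path that reaches Step 6 we have $\alpha^*\notin P$, as otherwise Step 4 would have returned. The shortest prefix $p$ of $\alpha^*$ that is not in $P$ lies in $\partial P$. By Step 5, the set $e$ meets $N(p)\subseteq I$. Thus $I$ hits the output of every path.

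Now suppose that $\psi$ is a **no**-instance, and let $|I|\le n/2$. Consider the guesses
$$e=U\setminus I,\qquad P=\{p: N(p)\subseteq I\},$$
together with assignments $\beta_\alpha$ such that $\psi(\alpha,\beta_\alpha)=0$. By Lemma 6 we have $|P|\le2Q$, so these guesses are allowed. They pass Step 4. They also pass Step 5, because $|e|\ge n/2\ge2$ and no $p\in\partial P$ has $N(p)\subseteq I$. This path outputs a set disjoint from $I$, so $I$ is not a hitting set. □

Combining the composition with the embedding gives the main result.

**Theorem 1.** *There is a deterministic polynomial-time algorithm that maps an instance $\psi$ of $\Sigma_2$-SAT to a circuit $\Gamma$ over $\wedge,\vee,\neg$ and an integer $k$ such that the following hold.*

- *If $\psi$ is a **yes**-instance, then $\Gamma$ is equivalent to a circuit over $\wedge,\vee,\neg$ with at most $k$ gates, negations included.*
- *If $\psi$ is a **no**-instance, then every binary circuit equivalent to $\Gamma$ has more than $1.04\,k$ gates.*

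*In particular, for each of the size measures of Section 2,* MINIMUM EQUIVALENT CIRCUIT *is $\Sigma_2^p$-complete under polynomial-time many-one reductions.*

*Proof.* Let $D$ be the set circuit from Lemma 7. Put
$$L=1000(|D|+20),\qquad k=1.002\,nL,\qquad F=\mathit{Embed}(D,L).$$
The number $k$ is an integer, and $|D|+20n\le nL/1000$. Let $\Gamma$ be the circuit for $F$ that Lemma 3 constructs from the trivial hitting set $[n]$.

If $\psi$ is a **yes**-instance, apply Lemma 3 to a hitting set of size at most $n/1000$. This gives a circuit for $F$ with at most $nL+nL/1000+nL/1000=k$ gates.

If $\psi$ is a **no**-instance, then Lemma 5 and $nL\ge2000$ give
$$C(F)\ \ge\ 1.05\,nL-2\ \ge\ 1.049\,nL\ >\ 1.04\,k .$$
Since $C(F)\le\mathrm{size}(F)$, this proves hardness.

For membership in $\Sigma_2^p$, accept if $k$ is at least the size of $\Gamma$. Otherwise guess a circuit of size at most $k$, and check equivalence with a universal quantifier. □

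**Corollary 1.** *Unless $\Sigma_2^p=\mathrm P^{\mathrm{NP}}$, no polynomial-time algorithm with an NP oracle computes, from a circuit for a function $F$, a number between $\mathrm{size}(F)$ and $1.04\cdot\mathrm{size}(F)$.*

*Proof.* On the instances of Theorem 1, such a number is at most $1.04\,k$ exactly when $\psi$ is a **yes**-instance. □

Call a circuit *minimum* if no smaller circuit is equivalent to it. Recognizing minimum circuits is in $\Pi_2^p$. One more guess transfers our lower bound to this problem, and even to an approximate version of it.

**Corollary 2.** *Let $\mathcal M$ be a set of circuits that contains all minimum circuits, and only circuits whose size is at most $1.04$ times the minimum for their function. If $\mathcal M\in\Sigma_2^p$, then $\Sigma_2^p=\Pi_2^p$.*

*Proof.* Map $\psi$ to $(\Gamma,k)$ by Theorem 1. We claim that $\psi$ is a **no**-instance if and only if there is a circuit $\Gamma'\in\mathcal M$ that is equivalent to $\Gamma$, is no larger than $\Gamma$, and has size greater than $1.04\,k$. For a **no**-instance, a minimum circuit equivalent to $\Gamma$ has these properties. For a **yes**-instance, every circuit in $\mathcal M$ that is equivalent to $\Gamma$ has size at most $1.04\,k$.

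If $\mathcal M\in\Sigma_2^p$, then guessing $\Gamma'$ and checking these properties is a $\Sigma_2^p$ computation. Hence $\Pi_2^p\subseteq\Sigma_2^p$. □

## 6 Conclusion

We have shown that minimizing general Boolean circuits is $\Sigma_2^p$-complete, and that the hardness persists under a constant approximation factor. Co-nondeterminism provides a family of sets that is hard to hit. The order in which a circuit evaluates its gates then makes it pay for a hitting set, a cost that fan-out does not remove.

Several questions remain. We have not optimized the factor $1.04$, but our lower bound never exceeds a small constant times the number of variables, so hardness for every constant factor would need another argument. Corollary 2 places the recognition of minimum circuits outside $\Sigma_2^p$ unless the hierarchy collapses, but it does not give $\Pi_2^p$-completeness under many-one reductions. Finally, our chains use polynomially many variables, so the construction does not apply when the function is given by its truth table.
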